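\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypotheses}{Hypotheses}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dirac}[1]{[\![#1]\!]}
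\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Singular sets of positive measure for integral varifolds \\
stationary for a quadratic integrand \\ with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Almost everywhere regularity of stationary integral varifolds is shown to
fail for translation invariant integrands which are arbitrarily close to the
area integrand and real analytic near all tangent planes that occur. This
happens in every dimension at least two and every codimension at least three.
In graph coordinates the integrands are, up to an additive constant, sums of
Dirichlet integrands with constant coefficients, and the varifolds are graphs
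of Lipschitzian multiple valued functions. On a set of positive measure the
quadratic tilt-excess decays faster than every power of the radius, yet every
point of that set is singular. Unique continuation fails already for two
components, whenever the two rational coefficient matrices are not
proportional.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\paragraph{Overview}
Whether an integral varifold solving an elliptic variational problem is smooth
near almost every point is decided at the points of higher multiplicity. The
question has two parts. One first shows that, at almost every such point, the
varifold approaches a single smooth sheet at a good rate. The decay estimates
for the quadratic tilt-excess of Menne \cite{Men12} are results of this kind.
One then has to show that the varifold coincides with that sheet, which is a
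unique continuation problem. For the area integrand both parts have now been
carried out.

The present paper shows that the second part cannot be derived from
ellipticity and analyticity. It fails for integrands arbitrarily close to area
whose Euler Lagrange system consists of three uncoupled Laplace equations with
constant coefficients. Classical solutions of such a system have every unique
continuation property. The failure is produced entirely by the interaction of
a bounded number of sheets.

\paragraph{Known results}
The notation is explained in Section \ref{sec:notation}.
\begin{hypotheses}
Suppose $m<n$ are positive integers, $U$ is an open subset of $\R^n$,
$\Psi:\G(n,m)\to\R$ is smooth and close to $1$, and $V$ is an $m$ dimensional
integral varifold in $U$ which is stationary for $\Psi$.
\end{hypotheses}
A point of $\spt\|V\|$ is called \emph{singular} if $\spt\|V\|$ is not an $m$
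dimensional submanifold of class $1$ near that point. The question is whether
the singular set has $\mathscr{H}^m$ measure zero.

Consider first $\Psi=1$. Allard \cite{All72} proved that the singular set is
nowhere dense. If stationarity is relaxed to a bound on the mean curvature,
the singular set may have positive measure, see \cite[8.1\,(2)]{All72} and
Brakke \cite[6.1]{Bra78}. For varifolds with integrable mean curvature, the
optimal almost everywhere decay rates of the tilt-excess and second order
rectifiability are due to Menne \cite{Men12,Men13} and Kolasi\'nski and Menne
\cite{KM17}. In the stationary case Brena, De~Lellis, and Franceschini
\cite{BDF25} obtained contact of infinite order with a smooth sheet at almost
every point. Brena, Decio, and De~Lellis \cite{BDD25} formulated the remaining
unique continuation step as a conjecture. Almost everywhere regularity is
proven in the recent preprint \cite{OA26a}, and the bound $m-1$ for the
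dimension of the singular set in \cite{OA26b}.

For $\Psi$ in a $C^2$ neighbourhood of $1$, the theory at multiplicity one is
the same as for area. De~Rosa and Tione \cite{DT22} proved almost everywhere
regularity of stationary single valued Lipschitzian graphs, and De~Rosa,
Firester, and Tsiamis \cite{DFT26} proved the analogue of Allard's regularity
theorem. The monotonicity formula is not available for such $\Psi$, see Allard
\cite{All74}, but these results show that its absence alone need not destroy
regularity.

The familiar sources of counterexamples do not apply to the problem treated
here. The irregular critical points of M\"uller and \v{S}ver\'ak \cite{MS03}
and Sz\'ekelyhidi \cite{Sze04} are critical with respect to variations of the
dependent variables. The failure of unique continuation discovered by Pli\'s
\cite{Pli61} requires coefficients which are not analytic.

\paragraph{Results of the present paper}
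The main theorem is the following. Its precise form is \ref{thm:main}.

\begin{citing}[\ref{thm:main} Theorem]
Suppose $m\ge2$, $n-m\ge3$, and $\varepsilon>0$.

Then there exist a positive integer $Q$ and a smooth integrand $\Psi$ with
$\|\Psi-1\|_{C^3}<\varepsilon$, whose nonparametric form is a quadratic
polynomial near the plane $T=\R^m\times\{0\}$, with the following property.

If $C$ is a closed, nowhere dense subset of $[0,1]$ containing $0$ and $1$,
then there exists $u:(0,1)^m\to\Q_Q(\R^{n-m})$ with $\Lip u<\varepsilon$ whose
graph $V$ is stationary for $\Psi$ and has all its tangent planes in the
region where $\Psi$ is quadratic. Every point $a=(x,0)$ with $x\in(0,1)^m$ and
$x_1\in C$ is singular, has density $Q$, and satisfies
\[
 \lim_{r\to0+}r^{-k}\int_{\ball(a,r)\times\G(n,m)}
 |S_\natural-T_\natural|^2\ud V(z,S)=0\quad\text{for every $k$}.
\]
\end{citing}

Taking for $C$ a Cantor set of large measure, one sees that the singular set
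may carry almost all of the mass. Thus the theorem of \cite{OA26a} does not
extend to any $C^3$ neighbourhood of the area integrand, even under the
assumption that the integrand is analytic near the tangent planes of the
varifold. Likewise the theorem of \cite{DT22} does not extend from single
valued to multiple valued graphs. The ordinary first variation of $V$ is a
Radon measure, so $V$ belongs to the class studied in \cite{Men12} with $p=1$.

The underlying functionals are of the form
\[
 \int\sum_{\alpha=1}^N\nabla u_\alpha\cdot g_\alpha\nabla u_\alpha
\]
where $g_1,\ldots,g_N$ are constant, positive definite, symmetric $2\times2$
matrices with rational entries.

\begin{citing}[\ref{thm:continuation} Theorem]
Suppose $g_1,\ldots,g_N$ are not all proportional.

Then there exist a positive integer $Q$ and a locally Lipschitzian function
$u:\R^2\to\Q_Q(\R^N)$ which is stationary for the above functional, vanishes
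on a half plane, and does not vanish identically.
\end{citing}

If the matrices are all proportional, Almgren's frequency function excludes
such a $u$, see \ref{rem:frequency}. Hence, among these functionals, unique
continuation for multiple valued functions characterises the Dirichlet
integral up to linear changes of variables.

The limits of these results are as follows. The varifolds are stationary, and
no minimising property is asserted. The number $Q$ is large and is not
estimated. The integrand $\Psi$ is analytic on a neighbourhood of the closure
of the set of tangent planes of $V$, but only smooth on the whole Grassmann
manifold. In codimension two, only the failure of unique continuation is
obtained.

\paragraph{Overview of proof}
The sheets of $u$ are graphs of polynomial solutions over polygons. Several
sheets may share their boundary curve over an edge. Stationarity then requires
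that their number, their total normal derivative, and their total energy agree
on the two sides. Apart from that, the sheets may be redistributed freely; in
particular, energy may pass from one component of $u$ to another. Hence $u$ is
described by a piecewise constant field of measures on a finite dimensional
space of polynomials, and stationarity becomes a system of \emph{linear}
equations for these measures, see Section \ref{sec:balanced}. One has to find
a solution which is nonnegative and integer valued.

\subparagraph{Second moments}
The equations are first solved for the second moments of the measures.
Consider a solution which grows like $e^{\xi\cdot x}$. The second moment of
the component $\alpha$ can be made positive definite provided this component
receives from the others a force $f_\alpha$ with
\[
 f_\alpha\cdot g_\alpha\xi>0,
\]
see \ref{lem:scalar}. The forces must add up to zero. This is impossible if
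the vectors $g_\alpha\xi$ are all parallel, as they are for the Dirichlet
integral, and possible otherwise. Since positive definiteness is an open
condition, $\xi$ may then be allowed to vary slowly. In this way one can
prescribe an amplitude which tends to zero on both sides of a strip, see
Section \ref{sec:global}.

\subparagraph{Integer multiplicities}
Positive definite second moments are realised by densities on ellipsoids,
which solve the full linear system. These densities are sampled on lattices
which become finer as the amplitude decreases. Sampling preserves the
equations exactly if the densities contain suitable spline factors. Three
local constructions in Section \ref{sec:integer} insert these factors, repair
positivity at the boundary of the ellipsoids, and change the lattice from
place to place. Only finitely many local patterns occur up to similarity, so
the sampled weights take finitely many values and can be replaced by integers.
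Finally, copies of the solution on the strip are placed in the gaps of $C$.

Two classical devices from spline theory are used: the passage from functions
on cones to compactly supported functions by finite differences, see
\cite{BHR93}, and the conditions of Strang and Fix \cite{SF73}. The idea of
letting the frequency of a solution become infinite within a finite distance
goes back to \cite{Pli61}. Measure valued relaxations of stationary multiple
valued functions were used for regularity purposes by Hirsch and Spolaor
\cite{HS23}. The proofs of the two theorems do not rely on any of the
regularity results quoted above.

\section{Notation}\label{sec:notation}

\paragraph{Varifolds and integrands}
Varifolds, $\|V\|$, and $\delta V$ are understood as in \cite{All72}. The
orthogonal projection onto $S\in\G(n,m)$ is $S_\natural$, and $\ball(a,r)$ is
a closed ball. A varifold $V$ in $U$ is \emph{stationary for
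$\Psi:\G(n,m)\to\R$} if $\int\Psi(S)\ud V(z,S)$ has vanishing derivative along
the flow of every smooth vector field with compact support in $U$. The
\emph{nonparametric form} of $\Psi$ is
\[
 \Psi^\S(A)=\Psi(\graph A)\det(1+A^\ast A)^{1/2}
 \quad\text{for linear $A:\R^m\to\R^{n-m}$}.
\]
Almgren's space of sums of $Q$ Dirac masses $\dirac{y}$ in $\R^k$ is denoted
by $\Q_Q(\R^k)$, see \cite{Alm00,DS11}.

\paragraph{Polynomials}
Throughout, $N\ge2$ and $g_1,\ldots,g_N$ are positive definite, symmetric
$2\times2$ matrices with rational entries. One writes
\[
 g_\alpha(\nu)=\nu\cdot g_\alpha\nu,\qquad
 q(A)=\sum_{\alpha=1}^Ng_\alpha(A_\alpha)
\]
for $\nu\in\R^2$ and matrices $A$ with rows $A_1,\ldots,A_N\in\R^2$. A vector
$\xi\in\R^2$ is \emph{admissible} if $g_1\xi,\ldots,g_N\xi$ span $\R^2$. The
counterclockwise rotation by a right angle is $J$.

Given a positive integer $d$, to be fixed in \ref{lem:system}, $\PP_\alpha$ is
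the space of real polynomials $P$ on $\R^2$ of degree at most $d$ with
$\Div(g_\alpha\nabla P)=0$. The elements of
$\PP=\PP_1\oplus\cdots\oplus\PP_N$ are regarded as maps from $\R^2$ to $\R^N$.
Those with integer coefficients form a lattice $\Lambda$ in $\PP$. For a line
$\ell=\{x:\nu\cdot x=c\}$, let $\PP_\ell$ be the space of all $R\in\PP$
vanishing on $\ell$. If $c=0$, the line is denoted by $\nu^\perp$. A line is
\emph{rational} if $(\nu,c)$ can be chosen in $\Z^3$.

\paragraph{Tensors}
The value of $K\in\Sym^2\PP$ on a quadratic form $\Phi$ is written $K[\Phi]$,
so that $(P\otimes P)[\Phi]=\Phi(P)$. One also regards $K$ as a symmetric map
from $\PP^\ast$ to $\PP$. The quadratic forms $q_x$ are defined by
$q_x(P)=q(DP(x))$ for $x\in\R^2$. The partial derivatives
$\partial_1,\partial_2$ act on $\PP$, and on $\Sym^2\PP$ by the product rule.
They act on quadratic forms by $K[\partial_i\Phi]=(\partial_iK)[\Phi]$.

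\paragraph{Fields}
A \emph{field} on an open set $\Omega\subset\R^2$ is a function, defined
almost everywhere, such that each compact square in $\Omega$ is cut by
finitely many lines into polygons on which the function is constant. The field
is \emph{rational} if the lines can be chosen rational. An \emph{edge} is an
open segment along each side of which the fields under consideration are
constant. The difference of the two values is the \emph{jump}.

The \emph{similarity} with data $y\in\R^2$, $r>0$, $a>0$ acts on points and on
$\PP$ by
\[
 x\mapsto y+rx,\qquad P\mapsto aP\big((\,\cdot-y)/r\big).
\]
It therefore acts on tensors, on measures on $\PP$, on subgroups of $\PP$, and
on fields of such objects. Absolutely continuous measures on $\PP$ are
identified with their densities.

\section{Balanced fields}\label{sec:balanced}
This section expresses stationarity as a linear condition on a field of
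measures, see \ref{lem:stationary}. It also shows, in \ref{lem:ellipsoid},
that the corresponding condition on second moments suffices to produce
solutions with continuous densities.

\begin{miniremark}\label{mr:basis}
For $\lambda=(\nu,c)\in\R^2\times\R$, $1\le\alpha\le N$, and $1\le j\le d$
define
\[
 R_{\alpha,j}(\lambda)(x)=(\det g_\alpha)^{-1/2}
 \im\Big(\big((Jg_\alpha\nu)\cdot x
 +\ii(\det g_\alpha)^{1/2}(\nu\cdot x-c)\big)^j\Big).
\]
The vectors $Jg_\alpha\nu$ and $(\det g_\alpha)^{1/2}\nu$ are orthogonal and
of equal length with respect to $g_\alpha$. Hence
$R_{\alpha,j}(\lambda)\in\PP_\alpha$. Its coefficients are homogeneous
polynomials of degree $j$ in $\lambda$ with rational coefficients. If
$\nu\ne0$, these elements form a basis of $\PP_\ell$ for
$\ell=\{x:\nu\cdot x=c\}$, because an element of $\PP_\ell$ is determined by
its normal derivative along $\ell$. If $c=0$, then
\begin{equation}\label{eq:normal}
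 \nabla R_{\alpha,j}(\lambda)(sJ\nu)=j\,(s\,g_\alpha(\nu))^{j-1}\nu
 \quad\text{for $s\in\R$}.
\end{equation}
\end{miniremark}

\begin{lemma}\label{lem:lines}
Suppose $w:\PP\to\C$ is real linear and nonzero.

Then the set of lines $\ell$ with $w|\PP_\ell=0$ is closed and nowhere dense.
In particular, the spaces $\PP_\ell$ corresponding to rational lines span
$\PP$.
\end{lemma}
\begin{proof}
By \ref{mr:basis} the condition is polynomial in $\lambda$, so it suffices to
show that the spaces $\PP_\ell$ corresponding to all lines span $\PP$. In a
complex coordinate $z$ adapted to $g_\alpha$, the space $\PP_\alpha$ is
spanned by $\re z-1$ and the functions $\re z^j$, $\im z^j$ with $1\le j\le d$.
Each of these vanishes on a line.
\end{proof}

\begin{definition}\label{def:balanced}
For a line $\ell$, let $\TT_\ell$ be the space of functions on $\PP_\ell$
spanned by the affine functions and the forms $q_x$ with $x\in\ell$. A signed
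measure $\psi$ on $\PP$ with continuous, compactly supported density is
\emph{$\ell$ neutral} if
\[
 \int_{\PP_\ell}\psi(P+R)\,\tau(R)\ud R=0
 \quad\text{whenever $P\in\PP$ and $\tau\in\TT_\ell$}.
\]
For a measure with finite support the integral is replaced by a sum. Moreover,
let
\[
 \AAA_\ell=\{S\in\Sym^2\PP_\ell:\text{$S[q_x]=0$ for $x\in\ell$}\}.
\]
A field of measures is \emph{balanced} if its jump across every edge is $\ell$
neutral, where $\ell$ is the line containing the edge. A field with values in
$\Sym^2\PP$ is \emph{balanced} if each such jump belongs to $\AAA_\ell$.
\end{definition}

\begin{remark}\label{rem:neutral}
Both notions are linear and invariant under similarities. Neutrality is
preserved by convolution with compactly supported measures and, for
differentiable densities, by differentiation. The elements of $\TT_\ell$ have
degree at most two. Therefore, if $R\in\PP_\ell$, then
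\[
 (\dirac{0}-\dirac{R})^{\ast3}\ast\psi\quad\text{and}\quad D_R^3\psi
\]
are $\ell$ neutral for \emph{every} compactly supported $\psi$ which is
continuous, respectively of class $3$. Here $D_R$ is the derivative in the
direction $R$.
\end{remark}

\begin{miniremark}\label{mr:variation}
Suppose $m\ge2$ and $n-m\ge N$. An element of $\PP$ is regarded as a map from
$\R^m$ to $\R^{n-m}$ which depends on the first two variables only and whose
last $n-m-N$ components vanish. The form $q$ is extended to all
$(n-m)\times m$ matrices by adding the squares of the new entries. Let
\[
 F=1+q/2.
\]
Suppose $X$ is a smooth vector field with compact support in
$\R^m\times\R^{n-m}$, and write $X(x,P(x))=(v(x),w(x))$. The first variation
of $\int F(DP)$ under the flow of $X$, acting on the graph of $P$, is the
integral of
\begin{equation}\label{eq:variation}
 F(DP)\Div v+DF(DP)\cdot(Dw-DP\circ Dv).
\end{equation}
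A locally Lipschitzian $Q$ valued function on an open set $G\subset\R^m$ is
called \emph{stationary} if the integral of \eqref{eq:variation}, summed over
its sheets, vanishes for all $X$ with compact support in $G\times\R^{n-m}$.
This includes both the inner and the outer variations of \cite{Alm00,DS11}. It
means that the graph is stationary for every integrand $\Psi$ with $\Psi^\S=F$
near the derivatives of the sheets.
\end{miniremark}

\begin{lemma}\label{lem:stationary}
Suppose $\theta$ is a balanced field on $\Omega$ whose values are sums of $Q$
Dirac masses, and $u(x)=\sum_{i=1}^Q\dirac{P_i(x)}$ whenever
$\theta(x)=\sum_{i=1}^Q\dirac{P_i}$.

Then $u$ is locally Lipschitzian and stationary on $\Omega\times\R^{m-2}$.
Suppose additionally that $\Omega$ is a strip or a half plane and that
$|P_i(x)|+|DP_i(x)|$ tends to zero, locally uniformly, as $x$ approaches
$\partial\Omega$. Then the extension of $u$ by $Q\dirac{0}$ is locally
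Lipschitzian and stationary on $\R^m$.
\end{lemma}
\begin{proof}
Taking $\tau=1$ in \ref{def:balanced}, one sees that $u$ is continuous across
the edges. Hence $u$ is locally Lipschitzian. For $P\in\PP$ one has
$\Div DF(DP)=0$, so the integral of \eqref{eq:variation} over the product of a
polygon with $\R^{m-2}$ equals the boundary integral of
\begin{equation}\label{eq:flux}
 F(DP)\,\nu\cdot v+(DF(DP)\nu)\cdot(w-DP\,v),
\end{equation}
where $\nu$ is the exterior unit normal. Fix a point $x$ of an edge on the
line $\ell$, and let $P=P_0+R$ range over a coset of $\PP_\ell$. Then $v$ and
$w$ at $x$ do not depend on $R$. Since the rows of $DR(x)$ are multiples of
$\nu$, the expression \eqref{eq:flux} is the sum of an affine function of $R$
and
\[
 \tfrac12q_x(R)\,\nu\cdot v-q_x(R)\,\nu\cdot v.
\]
Thus it belongs to $\TT_\ell$, and the contributions of th two sides of the
edge cancel.

For the second statement, let $\chi$ be a smooth function of $x$ which equals
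$1$ near the complement of $\Omega$, vanishes at distance $\delta$ from it,
and satisfies $0\le\chi\le1$ and $|D\chi|\le2/\delta$. The first variations of
$u$ and of $Q\dirac{0}$ both vanish on $(1-\chi)X$. On $\chi X$ their
integrands differ only on a set of measure $O(\delta)$, and there by
$O(1)+o(1)/\delta$. Let $\delta\to0$, and recall that $Q\dirac{0}$ is
stationary.
\end{proof}

\begin{lemma}\label{lem:ellipsoid}
Suppose $K$ is a balanced field of positive definite elements of $\Sym^2\PP$,
$k$ is a positive integer, and $\theta(x)$ is the probability measure with
density proportional to
\[
 P\mapsto\big(1-\langle K(x)^{-1}P,P\rangle\big)_+^{k+1}.
\]

Then $\theta$ is balanced. Its densities are of class $k$ and are positive
exactly in the interior of the ellipsoid
$E(x)=\{P:\langle K(x)^{-1}P,P\rangle\le1\}$.
\end{lemma}
\begin{proof}
Let $K$ and $K'$ be the values on the two sides of an edge on $\ell$. As
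$K-K'\in\Sym^2\PP_\ell$, the maps $K$ and $K'$ agree on the annihilator of
$\PP_\ell$. They map it onto a complement $Y$ of $\PP_\ell$, and
\[
 K=K_Y+K_0,\quad K'=K_Y+K_0'\quad\text{with}\quad
 K_Y\in\Sym^2Y,\quad K_0,K_0'\in\Sym^2\PP_\ell.
\]
Let $P\in Y$. By a linear change of the variable $R\in\PP_\ell$, the integrals
of $\theta(P+R)$ against $1$, $R$, and $R\otimes R$ are $c_0$, $0$, and
$c_2K_0$, where $c_0$ and $c_2$ depend on $P$ and $K_Y$ but not on $K_0$. It
remains to note that $K_0[q_x]=K_0'[q_x]$ for $x\in\ell$.
\end{proof}

\section{Second moments of exponential growth}\label{sec:exponential}
For $\xi\in\R^2$ let $B=(B_1,B_2)$ denote the pair of commuting operators
\[
 B_i=\xi_i-\partial_i\quad\text{on $\Sym^2\PP$}.
\]
Since the $\partial_i$ are nilpotent, $v\cdot B$ is invertible whenever
$v\cdot\xi\ne0$. The purpose of this section is to solve the pair of equations
\begin{equation}\label{eq:exp}
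 BK=\sum_\nu\nu\,S_\nu,\qquad\text{that is,}\qquad
 B_iK=\sum_\nu\nu_iS_\nu\quad\text{for $i=1,2$},
\end{equation}
with a positive definite $K$, finitely many $\nu\ne0$, and
$S_\nu\in\AAA_{\nu^\perp}$. One may think of $S_\nu$ as the density of jumps
across lines with normal $\nu$. A single component is treated in
\ref{lem:scalar}, the components are coupled in \ref{lem:system}, and the
result is converted into a balanced field in \ref{lem:compact}. Note that
\eqref{eq:exp} implies, as $B_1$ and $B_2$ commute,
\begin{equation}\label{eq:closed}
 \sum_\nu(J\nu\cdot B)S_\nu=0.
\end{equation}

\begin{lemma}\label{lem:scalar}
Suppose $1\le\alpha\le N$ and $H$ is a compact set of pairs
$(\xi,f)\in\R^2\times\R^2$ with $f\cdot g_\alpha\xi>0$.

Then the following holds for all sufficiently large $d$. If $(\xi,f)\in H$,
there exist a positive definite $K\in\Sym^2\PP_\alpha$ and finitely many
$S_\nu\in\Sym^2(\PP_\alpha\cap\PP_{\nu^\perp})$ satisfying \eqref{eq:exp} and
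\[
 \sum_\nu S_\nu[q_0]\,\nu=f.
\]
\end{lemma}
\begin{proof}
The assertion is unaffected by linear changes of $x$, under which $\xi$, $f$,
and $\nu$ transform as covectors, and by multiplying $g_\alpha$ by a positive
number. One may therefore assume $g_\alpha=1$ and $\xi=(2,0)$. Identify $\R^2$
with $\C$, so that $\re f>0$. Since $K$ and the $S_\nu$ may be multiplied by a
positive number, one may also assume that $h=\bar f/8$ ranges over a compact
subset of the disc
\begin{equation}\label{eq:disc}
 |h|^2<\re h.
\end{equation}

Use on $\PP_\alpha$ the real coordinate $p_0=P(0)$ and the complex coordinates
$p_j=\partial_z^jP(0)$ for $1\le j\le d$, and put $p_{d+1}=0$. Then
$\partial_zp_j=p_{j+1}$, $\partial_{\bar z}p_0=\bar p_1$, and
$\partial_{\bar z}p_j=0$ for $j\ge1$. Equation \eqref{eq:exp} says that
\begin{equation}\label{eq:complex}
 K[\Phi-\partial_z\Phi]=\tfrac12\sum_\nu\bar\nu\,S_\nu[\Phi],\qquad
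 K[\Phi-\partial_{\bar z}\Phi]=\tfrac12\sum_\nu\nu\,S_\nu[\Phi]
\end{equation}
for all complex valued quadratic forms $\Phi$.

First, \emph{the $S_\nu$ will be eliminated}. Let $\nu$ range over $2d+2$
pairwise nonparallel unit vectors. On $\PP_\alpha\cap\PP_{\nu^\perp}$ one has
$p_0=0$ and $p_j=\ii^{j-1}\bar\nu^jb_j$, where $b_1,\ldots,b_d$ are real
coordinates. Put
\[
 s_{j,k}(l)=\tfrac12\sum_\nu\bar\nu^{\,l}S_\nu[b_jb_k]
 \quad\text{for $j\ge k\ge1$}.
\]
A homogeneous polynomial of degree at most $2d+1$ vanishing at all $\nu$ is
zero. Hence, for each pair $(j,k)$, the numbers $s_{j,k}(l)$ with
$0\le l\le2d+1$ and $l$ of a fixed parity can be prescribed at will, subject
only to $s_{j,k}(0)$ being real. For $\Phi=p_jp_k$ and $\Phi=p_j\bar p_k$ the
equations \eqref{eq:complex} read
\begin{align*}
 K[p_jp_k-p_{j+1}p_k-p_jp_{k+1}]&=\ii^{j+k-2}s_{j,k}(j+k+1),\\
 K[p_jp_k]&=\ii^{j+k-2}s_{j,k}(j+k-1),\\
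 K[p_j\bar p_k-p_{j+1}\bar p_k]&=\ii^{j-k}s_{j,k}(j-k+1),\\
 K[p_j\bar p_k-p_j\bar p_{k+1}]&=\ii^{j-k}s_{j,k}(j-k-1).
\end{align*}
If $j=k$, the last equation is the conjugate of the third. The only other
restrictions are that the second and third right hand sides coincide if $k=1$,
and that the last one is purely imaginary if $j=k+1$. For $\Phi=p_0p_j$ the
right hand sides of \eqref{eq:complex} vanish. The remaining products are
conjugates of those considered. Consequently, the $S_\nu$ exist if and only if
\begin{align}
 K[p_0^2]&=2K[p_0p_1],\label{eq:a}\\
 K[p_0p_j]&=K[p_j\bar p_1]=K[p_jp_1]+K[p_0p_{j+1}]
 &&\text{for $1\le j\le d$},\label{eq:b}\\
 K[|p_{j+1}|^2]&=\re K[p_{j+1}\bar p_j]&&\text{for $1\le j<d$}.\label{eq:c}
\end{align}
Moreover, as $q_0=4|p_1|^2$,
\[
 \sum_\nu S_\nu[q_0]\,\nu=8\,\overline{s_{1,1}(1)}=8\,\overline{K[p_1^2]}.
\]

Next, \emph{$K$ will be constructed} as the covariance of centred Gaussian
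variables $p_0,\ldots,p_d$; thus $K[\,\cdot\,]$ now denotes expectation.
Prescribe
\[
 K[p_0^2]=2,\qquad K[p_0p_1]=K[|p_1|^2]=1,\qquad K[p_1^2]=h.
\]
The variables $\re p_1-p_0/2$ and $\im p_1$ are then uncorrelated with $p_0$
and have the covariance matrix
\[
 \frac12\begin{pmatrix}\re h&\im h\\ \im h&1-\re h\end{pmatrix},
\]
which is positive definite by \eqref{eq:disc}. Put $\mu=1-h$ and note
$\re\mu-|\mu|^2=\re h-|h|^2>0$. In what follows each $e_j$ is a rotation
invariant complex Gaussian variable independent of all variables introduced
before it. For $2\le j\le d-1$ define
\[
 p_j=\mu p_{j-1}+e_j,\qquad
 K[|e_j|^2]=(\re\mu-|\mu|^2)\,K[|p_{j-1}|^2].
\]
Then, for $1\le j\le d-1$,
\[
 K[p_0p_j]=K[p_j\bar p_1]=\mu^{j-1},\quad K[p_jp_1]=h\mu^{j-1},\quad
 K[|p_j|^2]=(\re\mu)^{j-1}.
\]
This gives \eqref{eq:a}, and \eqref{eq:b} and \eqref{eq:c} for $j\le d-2$.

To terminate the sequence, let $y$ be the complex linear combination of $p_0$,
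$p_1$, $\bar p_1$ with $K[yp_0]=K[yp_1]=K[y\bar p_1]=1$. The variable
$e=p_{d-1}-\mu^{d-2}p_1$ is independent of $p_0$ and $p_1$, and
$K[|e|^2]=(\re\mu)^{d-2}-|\mu|^{2(d-2)}$. Define
\[
 p_d=\mu^{d-1}y+e/2+e_d.
\]
Then $K[p_0p_d]=K[p_dp_1]=K[p_d\bar p_1]=\mu^{d-1}$, which gives \eqref{eq:b}
for $j=d-1$ and $j=d$. Finally,
\[
 \re K[p_d\bar p_{d-1}]-K[|p_d|^2]
 =\tfrac14(\re\mu)^{d-2}+O(|\mu|^{2d})-K[|e_d|^2],
\]
uniformly in $h$. Since $|\mu|^2<\re\mu$, for large $d$ a positive value of
$K[|e_d|^2]$ yields \eqref{eq:c} for $j=d-1$. All $e_j$ have positive
variance, so $K$ is positive definite.
\end{proof}

\begin{lemma}\label{lem:system}
Suppose $\Xi$ is a compact set of admissible unit vectors.

Then $d$ can be chosen with the following property. If $\xi$ is a positive
multiple of an element of $\Xi$, then \eqref{eq:exp} has a solution in which
$K\in\Sym^2\PP$ is positive definite, each $\nu$ has rational coordinates and
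satisfies $\xi\cdot J\nu>0$, and $S_\nu\in\AAA_{\nu^\perp}$.
\end{lemma}
\begin{proof}
By dilation it suffices to consider $\xi\in\Xi$. There exist $f_1,\ldots,f_N$
with
\begin{equation}\label{eq:forces}
 \sum_\alpha f_\alpha=0,\qquad f_\alpha\cdot g_\alpha\xi>0
 \quad\text{for all $\alpha$}.
\end{equation}
In fact, if for instance $g_1\xi$ and $g_2\xi$ are linearly independent,
choose $f_3,\ldots,f_N$ satisfying their inequalities and eliminate $f_2$.
The two remaining inequalities then concern independent linear functions of
$f_1$. The same $f_\alpha$ serve for all nearby $\xi$. As $\Xi$ is compact,
one can fix $d$ so that \ref{lem:scalar} applies to all pairs
$(\xi,f_\alpha)$ that occur. This yields $K_\alpha$ and $S_{\alpha,\nu}$.

The tensor $K=\sum_\alpha K_\alpha$ is positive definite. Let
$\mathscr{S}=\bigoplus_\alpha\Sym^2\PP_\alpha$, and let $M$ be the set of
$\nu$ with rational coordinates and $\xi\cdot J\nu>0$. It will be shown that
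$BK$ lies in the span of the elements $\nu S$ of $\R^2\otimes\mathscr{S}$ with
$\nu\in M$ and $S\in\mathscr{S}\cap\AAA_{\nu^\perp}$. Let $\Phi$ be a linear
functional annihilating these elements. It consists of a pair
$\Phi_\alpha=(\Phi_{\alpha,1},\Phi_{\alpha,2})$ of quadratic forms on
$\PP_\alpha$ for each $\alpha$.

For $\nu\ne0$ introduce coordinates $a_1,\ldots,a_d$ on
$\PP_\alpha\cap\PP_{\nu^\perp}$ by writing its elements as
\[
 R=\sum_{j=1}^d\frac{a_j}{j\,g_\alpha(\nu)^{j-1}}R_{\alpha,j}(\nu,0).
\]
By \eqref{eq:normal},
\begin{equation}\label{eq:energy}
 q_{sJ\nu}(R)=g_\alpha(\nu)\Big(\sum_ja_js^{j-1}\Big)^2.
\end{equation}
The space $\mathscr{S}\cap\AAA_{\nu^\perp}$ is the annihilator of the
coefficients of the powers of $s$ in $q_{sJ\nu}$. Hence, for $\nu\in M$, there
are numbers $c_k(\nu)$, \emph{independent of $\alpha$}, such that
\begin{equation}\label{eq:current}
 \nu\cdot\Phi_\alpha(R)=g_\alpha(\nu)\sum_{i,j}c_{i+j-2}(\nu)\,a_ia_j.
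\end{equation}
Evaluate the associated bilinear forms on $R_{\alpha,i}(\nu,0)$ and
$R_{\alpha,j}(\nu,0)$, where $i+j-2=k$. By \ref{mr:basis} it follows that, for
each $\alpha$, the function $g_\alpha(\nu)^{k+1}c_k(\nu)$ agrees on $M$ with a
homogeneous polynomial of degree $k+3$. Two of the quadratic polynomials
$g_\alpha(\nu)$ are not proportional, hence relatively prime, and $M$ is dense
in a half plane. Therefore $c_k$ agrees on $M$ with a homogeneous polynomial
of degree $k+3-2(k+1)=1-k$. That is, $c_0$ is linear, $c_1$ is constant, and
$c_k=0$ for $k\ge2$. With these functions \eqref{eq:current} holds for all
$\nu\ne0$, being a polynomial identity. By \eqref{eq:energy} it takes the form
\[
 \nu\cdot\Phi_\alpha=c_0(\nu)\,q_0+c_1\,(J\nu\cdot\partial)q_0
 \quad\text{on $\PP_\alpha\cap\PP_{\nu^\perp}$}.
\]
Applying \eqref{eq:closed} for the component $\alpha$ to the form $q_0$ gives
\[
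 \sum_\nu S_{\alpha,\nu}[(J\nu\cdot\partial)q_0]
 =\sum_\nu(J\nu\cdot\xi)\,S_{\alpha,\nu}[q_0]=\xi\cdot Jf_\alpha.
\]
Thus the value of $\Phi$ on $BK$ is
\[
 \sum_\alpha\sum_\nu S_{\alpha,\nu}[\nu\cdot\Phi_\alpha]
 =\sum_\alpha\big(c_0(f_\alpha)+c_1\,\xi\cdot Jf_\alpha\big),
\]
which vanishes by \eqref{eq:forces}.
\end{proof}

\begin{miniremark}\label{mr:laplace}
For $y\in\R^2$ let $\tau_y=\exp(-y\cdot\partial)$ be the action on $\Sym^2\PP$
of the translation $P\mapsto P(\,\cdot-y)$. For a field $Z$ on $\R^2$ with
values in $\Sym^2\PP$ define, whenever the integral converges absolutely,
\[
 \widehat Z(\xi)=\int e^{-\xi\cdot x}\tau_{-x}Z(x)\ud x
 =\int\exp(-x\cdot B)Z(x)\ud x.
\]
The translated field $(T_yZ)(x)=\tau_yZ(x-y)$ satisfies
$\widehat{T_yZ}(\xi)=e^{-\xi\cdot y}\widehat Z(\xi)$.
\end{miniremark}

\begin{lemma}\label{lem:compact}
Suppose $\Xi$, $d$, and $\xi$ are as in \ref{lem:system}.

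Then there exists a rational, balanced field $Z$ on $\R^2$ with values in
$\Sym^2\PP$ and compact support such that $\widehat Z(\xi)$ is positive
definite.
\end{lemma}
\begin{proof}
Take $K$ and $S_\nu$ from \ref{lem:system} and put
$S_\nu'=(J\nu\cdot B)S_\nu$. Translations along $\nu^\perp$ preserve
$\AAA_{\nu^\perp}$, hence $S'_\nu\in\AAA_{\nu^\perp}$. The rays
$\{sJ\nu:s>0\}$ lie in the half plane $\{x:\xi\cdot x>0\}$, and
$\sum_\nu S_\nu'=0$ by \eqref{eq:closed}. So there is a field $Z_0$ which
vanishes outside the convex cone spanned by these rays and which jumps exactly
across the rays, by $S'_\nu$ in the direction $\nu$. It is rational and
balanced. Partial integration yields
\[
 B\widehat{Z_0}(\xi)
 =\sum_\nu\nu\int_0^\infty\exp(-sJ\nu\cdot B)S_\nu'\ud s
 =\sum_\nu\nu\,S_\nu=BK,
\]
whence $\widehat{Z_0}(\xi)=K$. Define
\[
 Z=\prod_\nu(1-T_{J\nu})^{2d+1}Z_0.
\]
Since $(1-\tau_y)^{2d+1}=0$ on $\Sym^2\PP$, the factor belonging to $\nu$
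removes the jump $S'_\nu$ along all but a bounded part of its ray. Thus $Z$
has no jumps outside a bounded set. As it vanishes on a half plane, it has
compact support. Finally,
\[
 \widehat Z(\xi)=\prod_\nu(1-e^{-\xi\cdot J\nu})^{2d+1}K,
\]
and the scalar factor is positive.
\end{proof}

\section{Second moments of prescribed amplitude}\label{sec:global}
Here, copies of the fields of \ref{lem:compact} are superposed to form a
positive definite balanced field of size $e^\phi$, for a given function
$\phi$. Care is taken that only finitely many local patterns occur.

\begin{miniremark}\label{mr:situation}
The following situation will be studied: $\Xi$ and $d$ are as in
\ref{lem:system}, $0<\eta\le1/100$, $\Omega$ is a connected open subset of
$\R^2$, $\phi:\Omega\to\R$ is of class $2$ without critical points,
$\varrho=1/|\nabla\phi|$, and
\[
 \varrho(x)\nabla\phi(x)\in\Xi,\qquad
 \ball(x,\varrho(x)/\eta)\subset\Omega,\qquad
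 \varrho(x)^2|D^2\phi(x)|\le\eta
\]
for $x\in\Omega$. Note that $|\nabla\varrho|\le\eta$.
\end{miniremark}

\begin{miniremark}\label{mr:cells}
A \emph{cell} is a maximal closed dyadic square $W\subset\Omega$ whose side
length $r_W$ does not exceed $\inf_W\varrho$. The cells cover $\Omega$, and
$\varrho/4\le r_W\le\varrho$ on $W$. Let $y_W$ be the lower left corner of
$W$, and let $a_W$ be the integer power of $2$ with
$a_W\le e^{\phi(y_W)/2}<2a_W$. The similarity $\sigma_W$ with data $y_W$,
$r_W$, $a_W$ is called the \emph{chart} of $W$. It maps $\square=[0,1]^2$ onto
$W$ and $U_0=(-1,2)^2$ onto a set $U_W$ with closure in $\Omega$.

Cells $W$ and $W'$ are \emph{adjacent} if $U_W$ meets $U_{W'}$. In that case
$r_W/r_{W'}$ and $a_W/a_{W'}$ are bounded above and below. Hence the
similarities $\sigma_W^{-1}\sigma_{W'}$ of adjacent cells form a finite set,
and they have rational data. In particular, there is a bound $\Gamma_0$ for
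the number of sets $U_W$ containing a given point.

A field on $\Omega$ is \emph{of finite type} if it is rational and its pull
backs by the charts, restricted to $U_0$, form a finite set. A family of
rational fields $Y_W$ is \emph{of finite type} if $Y_W$ vanishes outside a
compact subset of $U_W$ and the fields $\sigma_W^{-1}Y_W$ form a finite set.
The sum of such a family is a field of finite type. Pointwise operations which
commute with similarities preserve finite type.
\end{miniremark}

\begin{lemma}\label{lem:global}
Suppose $\Xi$ and $d$ are as in \ref{lem:system}.

Then there exists $\eta>0$ such that, in the situation of \ref{mr:situation},
there is a balanced field $K$ of finite type on $\Omega$ whose values are
positive definite elements of $\Sym^2\PP$.
\end{lemma}
\begin{proof}
Each $\widehat Z$ is continuous if $Z$ has compact support. By
\ref{lem:compact} and compactness, there exist finitely many fields $Z_i$ as
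in that lemma and smooth functions $\omega_i\ge0$ with the following
properties: $\spt\omega_i\subset\{\xi:1/2\le|\xi|\le4\}$, the tensor
$\widehat{Z_i}(\xi)$ is positive definite for $\xi\in\spt\omega_i$, and
$\sum_i\omega_i>0$ on $\{t\xi:\xi\in\Xi,\,1\le t\le2\}$. Let $\sigma_{y,r}$ be
the similarity with data $y$, $r$, $1$. Given a small integer power $\delta$
of $2$, define
\[
 K=\sum_i\ \sum_r\ \sum_{y\in\Omega\cap\delta r\Z^2}
 \delta^2c_i(y,r)\,\sigma_{y,r}Z_i.
\]
Here $r$ runs through the integer powers of $2$, and $c_i(y,r)$ is the largest
integer multiple of $\delta\,4^{\lfloor\phi(y)/\log4\rfloor}$ not exceeding
$\omega_i(r\nabla\phi(y))e^{\phi(y)}$.

A term can be nonzero only if $\varrho(y)/2\le r\le4\varrho(y)$, and its
support lies in a ball $\ball(y,\Gamma r)$, where $\Gamma$ depends only on the
$Z_i$. Let $\eta$ be small compared with $1/\Gamma$. Then the sum is locally
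finite in $\Omega$, so $K$ is rational and balanced. For the terms meeting
$U_W$, each of the quantities $r/r_W$, $(y-y_W)/r_W$, and $c_i(y,r)/a_W^2$
ranges over a finite set independent of $W$. Thus $K$ is of finite type.

Fix $x\in\Omega$. Only those $r$ with $\varrho(x)/4\le r\le8\varrho(x)$
contribute to $K(x)$. For such $r$ put $\xi=r\nabla\phi(x)$ and $x'=(x-y)/r$.
For $|x'|\le\Gamma$ one has
\[
 c_i(y,r)=e^{\phi(x)}\big(\omega_i(\xi)e^{-\xi\cdot x'}+O(\eta+\delta)\big),
 \qquad
 (\sigma_{y,r}Z_i)(x)=\sigma_{x,r}\big(\tau_{-x'}Z_i(x')\big).
\]
The sum over $y$ is therefore a Riemann sum of mesh $\delta$ for the integral
in \ref{mr:laplace}. It equals
\[
 e^{\phi(x)}\sigma_{x,r}\big(\omega_i(\xi)\widehat{Z_i}(\xi)
 +O(\eta+\delta)\big),
\]
with constants depending only on the $Z_i$ and $\omega_i$. The maps
$\sigma_{x,\varrho(x)}^{-1}\sigma_{x,r}$ range over a compact set of
automorphisms, and one of the $r$ satisfies $1\le|\xi|\le2$. Consequently
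$e^{-\phi(x)}\sigma_{x,\varrho(x)}^{-1}K(x)$ differs by $O(\eta+\delta)$ from
a uniformly positive definite tensor. Choose $\eta$ and $\delta$ small.
\end{proof}

\section{Integer multiplicities}\label{sec:integer}
Throughout this section the situation is that of \ref{mr:situation}, $\eta$
and $K$ are as in \ref{lem:global}, and $E(x)$ is the ellipsoid of
\ref{lem:ellipsoid}. The aim is \ref{thm:integer}. It is preceded by three
lemmas. The first supplies positive mass on the boundary of the ellipsoids,
the second supplies the lattices, and the third shows that sampling can be
exact. A quadrilateral will be called \emph{enclosing} if it is convex, has
rational sides, contains $\square$ in its interior, and has its closure in
$U_0$.

\begin{lemma}\label{lem:margin}
There exists a family of finite type of balanced fields $Y_W$, whose values
are continuous, compactly supported densities, with the following two
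properties.
\begin{enumerate}
\item For $x\in\Omega$, the function $Y_W(x)$ is the sum of a nonnegative
continuous function and a continuous function with support in the interior of
$E(x)$.
\item For $x\in W$, the function $Y_W(x)$ is positive on $\partial E(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in the chart of $W$, making the same choices whenever the pull back of
$K$ is the same. Cut $U_0$ by finitely many rational lines into convex
polygons on which $K$ is constant. Let $G$ be one of them, with value $K_G$
and ellipsoid $E_G$. Suppose $x_0\in\square$ lies in the closure of $G$ and
$P_0\in\partial E_G$. The linear form $w=K_G^{-1}P_0$ is an exterior normal of
$E_G$ at $P_0$.

Near $x_0$ the polygons are sectors with vertex $x_0$. Suppose $G'$ is
separated from $G$ by a ray on a line $\ell$ with $w|\PP_\ell=0$. Then
$K_{G'}w=K_Gw=P_0$, so $P_0$ lies on $\partial E_{G'}$ and $w$ is again the
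exterior normal. Enlarge the sector of $G$ successively across all such rays.
The result is either a neighbourhood of $x_0$ or a sector whose bounding rays
lie on lines with $w|\PP_\ell\ne0$. Intersect it with a small triangle which
contains $x_0$ in its interior and whose sides lie on rational lines with
$w|\PP_\ell\ne0$, see \ref{lem:lines}. One obtains a polygon $\Delta$ with
closure in $U_0$ which contains the part of $G$ near $x_0$. For $x\in\Delta$
the ellipsoid $E(x)$ has the exterior normal $w$ at $P_0$, and the sides of
$\Delta$ lie on lines $\ell_1,\ldots,\ell_k$ with $w|\PP_{\ell_i}\ne0$.

Choose $R_i\in\PP_{\ell_i}$ with $w(R_i)<0$, so small that all points
$P_0+\sum_is_iR_i$ with $s\in\{0,1,2,3\}^k$ and $s\ne0$ lie in the interior of
$E(x)$ for $x\in\Delta$. Let $\psi\ge0$ be continuous, positive at $P_0$, and
supported in a small ball about $P_0$. Consider the field which equals
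\[
 (\dirac{0}-\dirac{R_1})^{\ast3}\ast\cdots\ast
 (\dirac{0}-\dirac{R_k})^{\ast3}\ast\psi
\]
on $\Delta$ and vanishes elsewhere. It is balanced by \ref{rem:neutral}. For
$x\in\Delta$ its value is the sum of $\psi$ and a function supported in the
interior of $E(x)$. By compactness of the set of pairs $(x_0,P_0)$, a finite
sum of such fields has the required properties.
\end{proof}

\begin{lemma}\label{lem:lattice}
There exist a positive integer $M$ and a field $L$ of finite type, whose
values are lattices in $\PP$ consisting of polynomials with rational
coefficients, with the following two properties.
\begin{enumerate}
\item If $x\in U_W$, then $\sigma_W(M\Lambda)\subset L(x)$.
\item The group $L+\PP_\ell$ is the same on both sides of every edge on a line
$\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiply the functions $R_{\alpha,j}$ of \ref{mr:basis} by a positive integer
so that they are polynomials in $(\lambda,x)$ with integer coefficients. By
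\ref{lem:lines} there are finitely many $\lambda_i\in\Z^3$ such that the
$R_{\alpha,j}(\lambda_i)$ generate a lattice $\Lambda_0$ of full rank in
$\PP$. By \ref{mr:cells} one can choose $M$ with
\[
 \sigma_W(M\Lambda)\subset\sigma_{W'}(\Lambda_0)
 \quad\text{whenever $W$ and $W'$ are adjacent}.
\]
The lines given by triples congruent to $\lambda_i$ modulo $M$ are dense among
all lines. Hence there is an enclosing quadrilateral $\Delta_i$ all of whose
sides are given by such triples. Let $L(x)$ be the group generated by the
elements $\sigma_WR_{\alpha,j}(\lambda_i)$ for all $\alpha$, $j$, and all $W$
and $i$ with $x\in\sigma_W\Delta_i$.

The field $L$ is of finite type. If $x\in W'$, then $L(x)$ contains
$\sigma_{W'}(\Lambda_0)$, which proves the first property. Suppose that a
generator $\sigma_WR_{\alpha,j}(\lambda_i)$ occurs on only one side of an edge
on $\ell$. Then the edge lies on a side of $\sigma_W\Delta_i$, given in the
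chart of $W$ by a triple $\lambda$ congruent to $\lambda_i$. Therefore
$R_{\alpha,j}(\lambda_i)-R_{\alpha,j}(\lambda)\in M\Lambda$ and
$\sigma_WR_{\alpha,j}(\lambda)\in\PP_\ell$. By the first property, the
generator belongs to $L+\PP_\ell$ on the other side as well.
\end{proof}

\begin{miniremark}\label{mr:sampling}
For $R\in\PP$ let $\beta_R$ be the threefold convolution power of the uniform
probability measure on the segment from $0$ to $R$. For a lattice $L$ in $\PP$
and a continuous, compactly supported density $\psi$, the \emph{sample} of
$\psi$ on $L$ is the measure
\[
 \operatorname{vol}(\PP/L)\sum_{P\in L}\psi(P)\dirac{P}.
\]
It does not depend on the normalisation of Lebesgue measure on $\PP$, and its
formation commutes with similarities.
\end{miniremark}

\begin{lemma}\label{lem:sampling}
Suppose $\ell$ is a line and $L^+$, $L^-$ are lattices in $\PP$ with
$L^++\PP_\ell=L^-+\PP_\ell$. Suppose $\psi^+$ and $\psi^-$ are densities whose
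difference is $\ell$ neutral, and $\psi^\pm$ is a finite sum of functions
\[
 \beta_{R_1}\ast\cdots\ast\beta_{R_k}\ast\psi,
\]
where $\psi$ is continuous with compact support and $R_1,\ldots,R_k$ is a
basis of $\PP_\ell$ contained in $L^\pm$.

Then the difference of the samples of $\psi^\pm$ on $L^\pm$ is $\ell$ neutral.
\end{lemma}
\begin{proof}
Omit the sign and let $L_\ell=L\cap\PP_\ell$, which is a lattice in
$\PP_\ell$. A nontrivial character of $\PP_\ell/L_\ell$ is nonconstant on one
of the segments from $0$ to $R_i$ and trivial at its end points. Hence the
Fourier transform of $\beta_{R_1}\ast\cdots\ast\beta_{R_k}$ vanishes to third
order at that character. It follows that, for $P\in L$ and $\tau$ of degree at
most two, the periodisation of $R\mapsto\psi^\pm(P+R)\tau(R)$ with respect to
$L_\ell$ has no nontrivial Fourier coefficients. Being continuous, it is
constant, and so
\[
 \operatorname{vol}(\PP/L)\sum_{R\in L_\ell}\psi^\pm(P+R)\tau(R)
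 =\operatorname{vol}\big(\PP/(L+\PP_\ell)\big)
 \int_{\PP_\ell}\psi^\pm(P+R)\tau(R)\ud R.
\]
The lattices $L^+$ and $L^-$ meet the same cosets of $\PP_\ell$, and the
factor on the right is the same for both. The conclusion follows.
\end{proof}

\begin{theorem}\label{thm:integer}
In the situation of \ref{mr:situation}, with $\eta$ as in \ref{lem:global},
there exist a positive integer $Q$ and a balanced field $\theta$ of finite
type on $\Omega$ each of whose values is a sum of $Q$ Dirac masses, not all
equal. In particular, for some $\Gamma<\infty$,
\begin{equation}\label{eq:size}
 |D^jP(x)|\le\Gamma\varrho(x)^{-j}e^{\phi(x)/2}
 \quad\text{for $P\in\spt\theta(x)$ and $j=0,1,2$}.
\end{equation}
\end{theorem}
\begin{proof}[Choice of constants]
Identify constant coefficient differential operators on $\PP$ with polynomials
on $\PP^\ast$. Consider all operators
\[
 D_{R_1}^3D_{R_2}^3D_{R_3}^3D_{R_4}^3,
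\]
where $R_i\in\PP_{\ell_i}$ and $\ell_1,\ldots,\ell_4$ are the lines containing
the sides of an enclosing quadrilateral. By \ref{lem:lines} these homogeneous
polynomials have no common complex zero other than the origin. By Hilbert's
Nullstellensatz there exist an integer $p\ge12$ and finitely many of these
operators, denoted by $\mathcal{D}_i$, with associated quadrilaterals
$\Delta_i$, such that every partial derivative of order $p$ is of the form
\begin{equation}\label{eq:null}
 \sum_i\mathcal{D}_i\mathcal{E}_i
 \quad\text{with operators $\mathcal{E}_i$ of order $p-12$}.
\end{equation}
Let $\theta_0$ be the field of \ref{lem:ellipsoid} with $k=p\Gamma_0$. It is
of finite type. Take $Y_W$ from \ref{lem:margin} and $M$, $L$ from
\ref{lem:lattice}.

Consider the segments along which $K$, $L$, or some $Y_{W'}$ jumps, together
with the sides of all $\sigma_{W'}\Delta_i$. In the charts of all cells $W$,
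those meeting $U_W$ lie on a finite set $\mathscr{L}$ of rational lines. For
each $\ell\in\mathscr{L}$ choose a basis of $\PP_\ell$ contained in
$M\Lambda$. Given a small rational $\varepsilon>0$, let $\beta$ be the
convolution of the measures $\beta_{\varepsilon R}$ for all members $R$ of all
these bases, and put $\beta_W=\sigma_W\beta$. None of the other choices
depends on $\varepsilon$.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Insertion of the splines]
The probability measure $\beta$ is supported within distance $O(\varepsilon)$
of the origin. So $\dirac{0}-\beta$ is a sum of first derivatives of measures
with total variation $O(\varepsilon)$ and support within distance
$O(\varepsilon)$ of the origin. By \eqref{eq:null},
\[
 (\dirac{0}-\beta)^{\ast p}=\sum_i\mathcal{D}_i\zeta_i,
\]
where $\zeta_i$ is a sum of derivatives of order $p-12$ of measures with total
variation $O(\varepsilon^p)$ and support within distance $O(\varepsilon)$ of
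the origin. For a field $\psi$ of densities define, in the chart of $W$,
\[
 (A_W\psi)(x)=\psi(x)-\sum_{i:\,x\in\Delta_i}
 \mathcal{D}_i(\zeta_i\ast\psi(x)).
\]
The operator $A_W$ changes $\psi$ only in $U_W$ and loses $p$ derivatives.

It preserves balanced fields. In fact, consider the term $i$ and an edge on
$\ell$. If the edge lies on a side of $\Delta_i$, then $\mathcal{D}_i$
contains a factor $D_R^3$ with $R\in\PP_\ell$, so the term is $\ell$ neutral
on each side separately. Otherwise its jump is either zero or obtained from
the jump of $\psi$ by convolution and differentiation. In both cases
\ref{rem:neutral} applies.

At each point the operators $A_W$ are convolutions, so they commute, and at
most $\Gamma_0$ of them differ from the identity. Hence
\[
 \theta_\varepsilon=\Big(\prod_WA_W\Big)\theta_0
\]
is a balanced field of finite type with continuous densities. For $x$ in a
neighbourhood of $W$, the operator $A_W$ is convolution with the image under
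$\sigma_W$ of $\dirac{0}-(\dirac{0}-\beta)^{\ast p}$, which is divisible by
$\beta$. Therefore
\begin{equation}\label{eq:divisible}
 \theta_\varepsilon(x)=\beta_W\ast\psi
 \quad\text{for some continuous, compactly supported $\psi$}.
\end{equation}
Moreover, in the chart of $W$, the density $\theta_\varepsilon(x)$ converges
uniformly to $\theta_0(x)$ as $\varepsilon\to0$, and its support lies within
distance $O(\varepsilon)$ of $E(x)$. This is uniform in $W$ and $x\in W$,
because only finitely many configurations occur.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Positivity]
By \ref{lem:margin} and finite type, there is $\gamma>0$ such that
$\theta_0(x)+\gamma\sum_WY_W(x)$ is positive on all of $E(x)$ for every $x$.
In the charts it is then bounded below by a positive constant on a
neighbourhood $E'(x)$ of $E(x)$ of fixed width. Define
\[
 \Theta=\theta_\varepsilon+\gamma\sum_W\beta_W\ast Y_W.
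\]
This field is balanced and of finite type. For small $\varepsilon$ the density
$\Theta(x)$ is positive on $E'(x)$, by uniform convergence. Outside $E'(x)$
the density $\theta_\varepsilon(x)$ vanishes, and each $\beta_W\ast Y_W(x)$ is
nonnegative there by the first property in \ref{lem:margin} and since
$\beta\ge0$. Thus $\Theta(x)\ge0$. Fix such an $\varepsilon$, small enough
that each $E(x)$ also contains at least two points of $\varepsilon L(x)$.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Conclusion]
Let $\theta_1(x)$ be the sample of $\Theta(x)$ on $\varepsilon L(x)$. This
defines a field of finite type of nonnegative measures, each with finite
support consisting of at least two points. Consider an edge on $\ell$ across
which one of the fields listed in the definition of $\mathscr{L}$ may jump.
Near a point of the edge, $\Theta$ is by \eqref{eq:divisible} a sum of
convolutions with measures $\beta_W$ for cells such that $U_W$ contains the
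point. Each of these $\beta_W$ has the factors required in
\ref{lem:sampling}, by the choice of $\mathscr{L}$ and the first property in
\ref{lem:lattice}. By the second property in \ref{lem:lattice} and
\ref{lem:sampling}, the field $\theta_1$ is balanced.

The masses of the atoms of $\theta_1$ form a finite set of positive numbers,
since $\theta_1$ is of finite type. The atoms are polynomials with rational
coefficients, the edges lie on rational lines $\ell$, and each such $\TT_\ell$
is spanned by functions taking rational values at rational points. So the
condition of being balanced is a system of homogeneous linear equations for
the masses with rational coefficients. Choose a basis, over the rationals, of
the span of the masses, and replace its members by nearby rational numbers.
This defines a map, linear over the rationals, which takes all the masses to
positive rational numbers. A multiple of it takes them to positive integers.
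Applying that multiple to the masses of $\theta_1$ yields a balanced field
$\theta$ of finite type with the same atoms and with integer masses. Its total
mass does not jump, so it equals a constant $Q$, as $\Omega$ is connected.
Finally, \eqref{eq:size} holds because in the charts the atoms form a finite
set.
\end{proof}

\section{The examples}\label{sec:examples}
The two theorems of the Introduction now follow by applying \ref{thm:integer}
to a half plane and to a strip.

\begin{theorem}\label{thm:continuation}
Suppose $g_1,\ldots,g_N$ are not all proportional.

Then there exist a positive integer $Q$, a closed half plane, and a locally
Lipschitzian, stationary function $u:\R^2\to\Q_Q(\R^N)$ such that
$u=Q\dirac{0}$ on the half plane, whereas $\spt u(x)$ has at least two points
for almost all $x$ in its complement.
\end{theorem}
\begin{proof}
There is an admissible unit vector $\xi$. Let $\Xi=\{\xi\}$, $t=\xi\cdot x$,
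$\Omega=\{x:t>0\}$, and $\phi=\kappa(t-1/t)$. Then
\[
 \varrho=\frac{t^2}{\kappa(1+t^2)}\le\frac{t}{2\kappa},\qquad
 \varrho^2|D^2\phi|=\frac{2t}{\kappa(1+t^2)^2}\le\frac1\kappa.
\]
For large $\kappa$ one may apply \ref{thm:integer}. By \eqref{eq:size} the
sheets and their derivatives tend to zero as $t\to0$, so \ref{lem:stationary}
yields $u$. The last assertion holds since distinct polynomials agree only on
a null set.
\end{proof}

\begin{remark}\label{rem:frequency}
If all $g_\alpha$ are proportional, linear changes of the variables and of the
values turn $q$ into the Dirichlet integrand. The monotonicity of Almgren's
frequency function, see \cite{Alm00} or \cite[Section 3.4]{DS11}, uses only
the inner and outer variations. It implies that a locally Lipschitzian
stationary function on $\R^2$ which vanishes on a disc vanishes identically.
Accordingly, the inequalities \eqref{eq:forces} have no solution in this case.
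\end{remark}

\begin{theorem}\label{thm:main}
Suppose $m\ge2$, $n-m\ge3$, $\varepsilon>0$, and $T=\R^m\times\{0\}$.

Then there exist a positive integer $Q$, a smooth function
$\Psi:\G(n,m)\to\R$, a positive definite quadratic form $q$, and $\delta>0$
such that
\[
 \|\Psi-1\|_{C^3}<\varepsilon,\qquad
 \Psi^\S(A)=1+q(A)/2\quad\text{for $|A|\le\delta$},
\]
with the following property.

If $C$ is a closed, nowhere dense subset of $[0,1]$ containing $0$ and $1$,
and $Z=\{(x,0):x\in(0,1)^m,\,x_1\in C\}$, then there exists
$u:(0,1)^m\to\Q_Q(\R^{n-m})$ with $\Lip u<\varepsilon$ such that the integral
varifold $V$ associated to its graph in $U=(0,1)^m\times\R^{n-m}$ satisfies
the following four statements.
\begin{enumerate}
\item\label{it:stat} The derivatives of the sheets of $u$ have norm at most
$\delta/2$, and $V$ is stationary for $\Psi$.
\item\label{it:decay} If $a\in Z$, then $\|V\|$ has density $Q$ at $a$ and,
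for every $k$,
\[
 \lim_{r\to0+}r^{-k}\int_{\ball(a,r)\times\G(n,m)}
 |S_\natural-T_\natural|^2\ud V(z,S)=0.
\]
\item\label{it:sing} Every point of $Z$ is singular. In particular, the
singular set has $\mathscr{H}^m$ measure at least $\mathscr{L}^1(C)$.
\item\label{it:radon} $\|\delta V\|$ is a Radon measure.
\end{enumerate}
\end{theorem}
\begin{proof}[Construction]
For a small rational $\delta>0$ let $N=3$ and
\[
 g_1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
 g_2=\begin{pmatrix}1+\delta^2&0\\0&1\end{pmatrix},\qquad
 g_3=\begin{pmatrix}1&\delta^2\\\delta^2&1\end{pmatrix}.
\]
The eigenvectors of $g_2$ lie on the axes and those of $g_3$ on the diagonals.
Hence every nonzero vector is admissible, and one may take for $\Xi$ the unit
circle.

Let $q$ and $F$ be as in \ref{mr:variation}. Fix a smooth function $\chi$ with
$\chi(A)=1$ for $|A|\le1$ and $\chi(A)=0$ for $|A|\ge2$. Define
\[
 \Psi(\graph A)=1+\chi(A/\delta)\big(F(A)\det(1+A^\ast A)^{-1/2}-1\big),
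\]
and $\Psi=1$ on planes which are not graphs. One has
$q(A)-|A|^2=O(\delta^2|A|^2)$, and $\det(1+A^\ast A)^{1/2}$ agrees with
$1+|A|^2/2$ up to terms of fourth order. So, for $|A|\le2\delta$ and $j\le3$,
the derivatives of order $j$ of the last bracket are $O(\delta^{4-j})$.
Therefore $\|\Psi-1\|_{C^3}=O(\delta)$. Fix $\delta$ so that this norm is less
than $\varepsilon$.

On $\Omega=(0,1)\times\R$ let $s=x_1(1-x_1)$ and $\phi=\kappa(x_2-1/s)$. Then
$\varrho$ is comparable to $s^2/\kappa$, and $\varrho^2|D^2\phi|=O(s/\kappa)$.
For large $\kappa$ one obtains $Q$ and $\theta$ from \ref{thm:integer}. By
\eqref{eq:size} there are numbers $\Gamma_k$ with
\[
 |D^jP(x)|\le\Gamma_k\,s^ke^{\kappa x_2/2}
 \quad\text{for $P\in\spt\theta(x)$, $j\le2$, and all $k$}.
\]

Let $c>0$ be small. For each component $I=(t,t+l)$ of $[0,1]\setminus C$ let
$\theta_I$ be the image of $\theta$ under the similarity with data
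\[
 y=(t,0),\qquad r=l,\qquad a=c\,e^{-\kappa/l}.
\]
It is a balanced field on $I\times\R$. Let $u_I$ be the associated function of
\ref{lem:stationary}, extended by $Q\dirac{0}$; it is stationary on $\R^m$.
Define $u(x)=u_I(x)$ if $x_1\in I$, and $u(x)=Q\dirac{0}$ if $x_1\in C$. Since
$l^{-k-2}e^{-\kappa/(2l)}$ is bounded for $0<l\le1$, every sheet $P$ of $u$ at
$x\in(0,1)^m$ satisfies
\begin{equation}\label{eq:flat}
 |P(x)|+|DP(x)|\le c\,\Gamma_k'\dist(x_1,C)^k\quad\text{for all $k$},
\end{equation}
with $\Gamma'_k$ independent of $I$. Fix $c$ so small that
$\Lip u<\varepsilon$ and $|DP(x)|\le\delta/2$.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Proof of \eqref{it:stat} and \eqref{it:decay}]
Let $V_I$ and $V_0$ be the varifolds in $U$ associated to $u_I$ and
$Q\dirac{0}$. Then
\[
 V=V_0+\sum_I(V_I-V_0).
\]
The series converges in total variation, as the term $I$ has mass $O(l)$. Each
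$V_I$, as well as $V_0$, is stationary for $\Psi$ by \ref{mr:variation}. This
proves \eqref{it:stat}. Statement \eqref{it:decay} follows from
\eqref{eq:flat}.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Proof of \eqref{it:sing}]
Suppose $\spt\|V\|$ were a submanifold of class $1$ near $a=(x,0)\in Z$. By
\eqref{eq:flat} its tangent plane at $a$ would be $T$, so near $a$ it would be
the graph of a single valued function. However, $C$ is nowhere dense and the
values of $\theta$ have at least two atoms. Hence there are points $x'$
arbitrarily close to $x$ for which $\spt u(x')$ has at least two points. By
\eqref{eq:flat} these points tend to $0$ as $x'\to x$, which is a
contradiction.
\renewcommand{\qedsymbol}{}
\end{proof}
\begin{proof}[Proof of \eqref{it:radon}]
Repeat the computation of \ref{lem:stationary} for $V_I$ with the area
integrand in place of $F$. The interior terms are $O(|D^2P|\,|X|)$. The
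boundary integrand \eqref{eq:flux} equals $\nu\cdot v+O(|DP|\,|X|)$, and the
terms $\nu\cdot v$ cancel across each edge. The boundary of the strip
contributes nothing, as in \ref{lem:stationary}. Since $\theta$ is of finite
type, its edges in a cell $W$ have total length $O(r_W)$. Thus, by
\eqref{eq:size} and scaling,
\[
 \|\delta V_I\|(U)\le\Gamma e^{-\kappa/l}
 \int_{\Omega\cap\{x_2<\Gamma/2+1/l\}}\varrho^{-2}e^{\phi/2}\ud x
 \le\Gamma'e^{-\kappa/(2l)}
\]
with $\Gamma$ and $\Gamma'$ independent of $I$. The right hand side is $O(l)$,
hence summable over $I$.
\end{proof}

\begin{remark}
The singularities in $Z$ are not merely contacts between smooth sheets. A
graph of class $2$ with small slope which is stationary for $\Psi$ is real
analytic, so it cannot have contact of infinite order with $T$ without lying
in $T$. Hence $V$ is not a finite sum of such graphs near any point of $Z$.
\end{remark}

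\begin{remark}
At $\mathscr{H}^m$ almost every $a\in Z$, the set where the multiplicity of
$V$ is less than $Q$ has density zero, because $V$ has multiplicity $Q$ on
$Z$. This is the density condition underlying the pointwise decay theorem of
\cite{Men12}. The example shows that this condition, together with decay of
the tilt-excess of every order, does not imply regularity once the integrand
is anisotropic.
\end{remark}

\begin{thebibliography}{DFT26}
\addcontentsline{toc}{section}{References}

\bibitem[All72]{All72} W.~K. Allard. On the first variation of a varifold.
\emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[All74]{All74} W.~K. Allard. A characterization of the area integrand.
In \emph{Symposia Mathematica, Vol.~XIV}, pages 429--444. Academic Press,
1974.

\bibitem[Alm00]{Alm00} F.~J. Almgren, Jr. \emph{Almgren's big regularity
paper}. World Scientific, 2000.

\bibitem[BDD25]{BDD25} C.~Brena, S.~Decio, and C.~De~Lellis. Remarks and
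conjectures on stationary varifolds. \emph{Rend. Lincei Mat. Appl.},
36:409--443, 2025.

\bibitem[BDF25]{BDF25} C.~Brena, C.~De~Lellis, and F.~Franceschini.
$C^\infty$ rectifiability of stationary varifolds. arXiv:2503.00649, 2025.

\bibitem[BHR93]{BHR93} C.~de~Boor, K.~H\"ollig, and S.~Riemenschneider.
\emph{Box splines}. Springer, 1993.

\bibitem[Bra78]{Bra78} K.~A. Brakke. \emph{The motion of a surface by its mean
curvature}. Princeton University Press, 1978.

\bibitem[DFT26]{DFT26} A.~De~Rosa, B.~Firester, and R.~Tsiamis. Regularity of
varifolds with bounded anisotropic first variation. arXiv:2609.20459, 2026.

\bibitem[DS11]{DS11} C.~De~Lellis and E.~Spadaro. $Q$-valued functions
revisited. \emph{Mem. Amer. Math. Soc.}, 211(991), 2011.

\bibitem[DT22]{DT22} A.~De~Rosa and R.~Tione. Regularity for graphs with
bounded anisotropic mean curvature. \emph{Invent. Math.}, 230:463--507, 2022.

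\bibitem[HS23]{HS23} J.~Hirsch and L.~Spolaor. Dimension of the singular set
for $2$-valued stationary Lipschitz graphs. Preprint, 2023.

\bibitem[KM17]{KM17} S.~Kolasi\'nski and U.~Menne. Decay rates for the
quadratic and super-quadratic tilt-excess of integral varifolds. \emph{NoDEA
Nonlinear Differential Equations Appl.}, 24, 2017. arXiv:1501.07037.

\bibitem[Men12]{Men12} U.~Menne. Decay estimates for the quadratic tilt-excess
of integral varifolds. \emph{Arch. Ration. Mech. Anal.}, 204:1--83, 2012.
arXiv:0909.3253.

\bibitem[Men13]{Men13} U.~Menne. Second order rectifiability of integral
varifolds of locally bounded first variation. \emph{J. Geom. Anal.},
23:709--763, 2013.

\bibitem[M\v{S}03]{MS03} S.~M\"uller and V.~\v{S}ver\'ak. Convex integration
for Lipschitz mappings and counterexamples to regularity. \emph{Ann. of Math.
(2)}, 157:715--742, 2003.

\bibitem[OA26a]{OA26a} OpenAI. Almost-everywhere regularity of stationary
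integral varifolds. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[OA26b]{OA26b} OpenAI. A codimension-one bound for the singular set of
a stationary integral varifold. Preprint, \texttt{github.com/openai/math},
October 2026.

\bibitem[Pli61]{Pli61} A.~Pli\'s. A smooth linear elliptic differential
equation without any solution in a sphere. \emph{Comm. Pure Appl. Math.},
14:599--617, 1961.

\bibitem[SF73]{SF73} G.~Strang and G.~Fix. A Fourier analysis of the finite
element variational method. In \emph{Constructive aspects of functional
analysis}, pages 793--840. Edizioni Cremonese, 1973.

\bibitem[Sz\'e04]{Sze04} L.~Sz\'ekelyhidi, Jr. The regularity of critical
points of polyconvex functionals. \emph{Arch. Ration. Mech. Anal.},
172:133--152, 2004.

\end{thebibliography}
\end{document}
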